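\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\vp}{\varphi}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\begin{document}

\title[Szemer\'edi's theorem with gaps in a Cantor set]{A polynomial Szemer\'edi theorem with gaps in a nonlinear Cantor set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K\subset(0,\infty)$ be the attractor of a $C^2$ iterated function system that is not conjugate to a linear one. We prove that, for every sufficiently large $\lambda$, a set of positive density in $\R^d$ contains any prescribed polynomial pattern $x,x+P_1(t),\dots,x+P_\ell(t)$ with $t\in\lambda K$. The dimension of $K$ may be arbitrarily small. The proof extends the polynomial Fourier decay of nonlinear self-conformal measures from characters to multiple correlation functions of all orders.
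\end{abstract}

\maketitle

\section{Introduction}

Let $I\subset(0,\infty)$ be a compact interval and let $\vp_1,\dots,\vp_q:I\to I$ be $C^2$ maps with $0<|\vp_i'|<1$. Their attractor is the nonempty compact set $K$ with $K=\bigcup_i\vp_i(K)$. We call the system \emph{nonlinear} if $K$ has more than one point and there is no $C^2$ diffeomorphism $h$ of $I$ onto an interval such that $(h\circ\vp_i\circ h^{-1})''$ vanishes on $h(K)$ for all $i$. No separation condition is imposed.

\begin{thm}\label{thm:main}
Let $K$ be the attractor of a nonlinear system and let $P_1,\dots,P_\ell:\R\to\R^d$ be polynomials that vanish at $0$. If $E\subset\R^d$ is measurable and has positive upper Banach density, then there is $\lambda_0$ such that for every $\lambda\ge\lambda_0$ we have
\begin{equation}\label{pattern}
x,\ x+P_1(t),\ \dots,\ x+P_\ell(t)\in E
\end{equation}
for some $x\in\R^d$ and some $t\in\lambda K$.
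\end{thm}

For example, $K$ may be the set of numbers in $(0,1)$ whose continued fraction digits all belong to $\{a,a+1\}$, for a fixed integer $a\ge1$. The dimension of this set tends to zero as $a\to\infty$.

The first result valid at all large scales is due to Furstenberg, Katznelson and Weiss \cite{FKW}: a planar set of positive density determines every large distance. Bourgain's proof \cite{Bou86} uses only that the set of permitted differences carries a probability measure with decaying Fourier transform; see also Kolountzakis \cite{Kol}. This is a property of many Cantor sets. For continued fraction sets it was proved by Kaufman \cite{Kau80} and by Queff\'elec and Ramar\'e \cite{QR}, and for limit sets of convex cocompact Fuchsian groups by Bourgain and Dyatlov \cite{BD}. Polynomial decay for all nonlinear systems is a theorem of Algom, Rodriguez Hertz and Wang \cite{ARW} and of Baker and Sahlsten \cite{BS}. Theorem \ref{thm:main} for the pattern $x,x+t$ follows from these works.

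The problem we address is whether the same is true for longer patterns. We know of no earlier result for a dynamically defined Cantor set, even for $x,x+t,x+2t$. Cook, Magyar and Pramanik \cite{CMP} and Durcik and Kova\v{c} \cite{DK} found progressions with gaps on dilates of an $\ell^p$ sphere in high dimensions by estimating Gowers norms of the gap measure. That method is unavailable for thin sets. If $K$ has upper box dimension below $1/2$, then $K+K$ is a null set, so every probability measure on $K$ has infinite $U^2$ norm. In the integers, Szemer\'edi's theorem holds with gaps in Cantor sets defined by missing digits \cite{FK,BFLMR}. Those sets are built from sums, a structure that $K$ need not have.

Fourier decay alone does not suffice, as an adaptation of an example in \cite{Bou86} shows. Let $C$ be the middle third Cantor set. Then $K=\sqrt{1+C}$ is the attractor of the maps $\sqrt{(x^2+2)/3}$ and $\sqrt{(x^2+4)/3}$ on $[1,\sqrt2]$, and it carries measures with polynomial Fourier decay \cite{Kau84,BB}. The set
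\[
E=\{x:\operatorname{dist}(x^2/2,\Z)<1/100\}
\]
has positive density, and $x,x+t,x+2t\in E$ forces $\operatorname{dist}(t^2,\Z)<1/25$. On the other hand $3^nC/2\subset\Z+[0,\frac12]$. So if $\lambda^2=3^n/2-1/10$ and $t\in\lambda K$, then $t^2\in\Z+[\frac3{10},\frac9{10}]$. Thus nonlinearity in Theorem \ref{thm:main} cannot be replaced by the assumption that the maps are analytic and not affine. We do not classify the systems that are conjugate to linear ones.

Theorem \ref{thm:main} rests on a smoothing inequality. Fix a nonlinear system and a probability vector $(p_1,\dots,p_q)$ with positive entries. Let $\mu$ be the probability measure on $K$ with $\mu=\sum_ip_i(\vp_i)_*\mu$. Choose an even Schwartz function $\psi$ with $\mathbf 1_{[-1,1]}\le\widehat\psi\le\mathbf 1_{[-2,2]}$, and for a measure $\nu$ put
\[
S_R\nu=\nu*R\psi(R\,\cdot),\qquad \Delta_R\nu=S_{2R}\nu-S_R\nu .
\]
A \emph{flow} is a jointly measurable, measure preserving action $(T^v)_{v\in\R^d}$ on a standard probability space $X$. We write $T^vf=f\circ T^v$.

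\begin{thm}\label{thm:smoothing}
For all $\ell,D\ge1$ there are $C,\gamma>0$, depending only on $\ell$, $D$ and the data just fixed, with the following property. For every flow, all polynomials $P_i:\R\to\R^d$ of degree at most $D$, all functions with $\|f_i\|_\infty\le1$ and all $R\ge1$,
\[
\Big\|\int\prod_{i=1}^\ell T^{P_i(t)}f_i\;d(\mu-S_R\mu)(t)\Big\|_{L^2(X)}\le CR^{-\gamma}.
\]
\end{thm}

The bound is uniform in the coefficients of the polynomials. The case $\ell=D=1$ is equivalent to the polynomial decay of $\widehat\mu$ proved in \cite{ARW,BS}. We record two further consequences. The first is a gap estimate for bounded sets, of the type studied in \cite{DK}.

\begin{cor}\label{cor:cube}
For every finite $V\subset\R^d$ and $\varepsilon>0$ there is $\delta=\delta(K,V,\varepsilon)>0$ with the following property. If $E\subset[0,1]^d$ has measure at least $\varepsilon$, then there is $\lambda_0\ge\delta$ such that, for every $\lambda\in[\lambda_0,2\lambda_0]$, the set $E$ contains $x+tV$ for some $x$ and some $t\in\lambda K$.
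\end{cor}

\begin{cor}\label{cor:erg}
For every flow, all polynomials $P_i$ and all bounded $f_i$, the averages $\int\prod_iT^{P_i(\lambda t)}f_i\,d\mu(t)$ converge in $L^2(X)$ as $\lambda\to\infty$. The limit is the same as with Lebesgue measure on $[0,1]$ in place of $\mu$.
\end{cor}

For related work on dilated measures in nilmanifolds, see Kra, Shah and Sun \cite{KSS}.

As in \cite{Bou86,Bou88}, we split the count of patterns into a smooth main term and dyadic frequency pieces, each of which must gain a power. The only property of correlation functions needed for these pieces is that finitely many van der Corput steps make them constant.

\begin{defi}
Let $\mathcal C_0$ be the set of constant functions on $\R$ of modulus at most one. For $k\ge1$, let $\mathcal V_k$ consist of the continuous maps $G$ from $\R$ to the unit ball of a Hilbert space such that $t\mapsto\langle G(t+h),G(t)\rangle$ belongs to $\mathcal C_{k-1}$ for every $h\in\R$. Let $\mathcal C_k$ consist of the functions $\langle G(t),v\rangle$ with $G\in\mathcal V_k$ and $\|v\|\le1$. For a complex measure $\nu$ put
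\[
[\nu]_k=\sup_{F\in\mathcal C_k}\Big|\int F\,d\nu\Big| .
\]
\end{defi}

By induction, the classes $\mathcal C_k$ are translation invariant and increase with $k$. For $k\ge1$ we have $[\nu]_k=\sup_{G\in\mathcal V_k}\|\int G\,d\nu\|$.

\begin{lem}\label{lem:main}
For every $k$ there is $\gamma>0$ such that $[\Delta_R\mu]_k\lesssim_k R^{-\gamma}$ for all $R\ge1$.
\end{lem}

Section \ref{sec:reduction} derives all the results above from this lemma. Section \ref{sec:nonconc} contains non-concentration estimates for the system, and Section \ref{sec:main} proves the lemma.

The idea is as follows. At resolution $1/R$, the measure $\mu$ is close to a sum of convolutions $\rho_j*\nu_j$. Here $\nu_j$ is a short piece of the Cantor set and $\rho_j$ records where that piece occurs. Fourier decay for $\nu_j$, together with an estimate of order $k-1$ for $\rho_j$, gives an estimate of order $k$ for $\rho_j*\nu_j$. This step is related to Viola's proof \cite{Vio} that sums of small-bias distributions fool polynomials over finite fields. The difficulty is that $\rho_j$ is not a copy of $\mu$. It is discrete, it is conditioned on the value of a derivative, and it has to be examined slightly beyond its natural resolution. We therefore run the induction over a class of weighted discrete measures that is stable under this operation.

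\medskip
\noindent{\bf Notation.} We write $x\lesssim y$ if $x\le Cy$, where $C$ may depend on the system, the probability vector, $\psi$ and $k$. We write $x\approx y$ if $x\lesssim y\lesssim x$, and $x\in\theta^{a\pm s}$ if $\theta^{a-s}\le x\le\theta^{a+s}$. The total variation of a measure $\nu$ is $\|\nu\|$, and $\widehat\nu(\xi)=\int e^{-2\pi i\xi t}\,d\nu(t)$. Note that $[\nu]_k\le\|\nu\|$.

\section{Reduction to the main lemma}\label{sec:reduction}

The next lemma is the PET induction of Bergelson \cite{Ber}. We give the argument because we need uniformity in the coefficients and in the shifts.

\begin{lem}\label{lem:pet}
Given $\ell$ and $D$, there is $k$ such that $F(t)=\int_X\prod_{i=0}^\ell T^{P_i(t)}f_i$ belongs to $\mathcal C_k$ whenever $T$ is a flow, $\deg P_i\le D$ and $\|f_i\|_\infty\le1$.
\end{lem}

\begin{proof}
By invariance of the measure we may take $P_0=0$. After absorbing factors into $f_0$, we may assume that $P_1,\dots,P_\ell$ are nonconstant. The type of the family is $(w_D,\dots,w_1)$, where $w_j$ is the number of distinct leading coefficients among its members of degree $j$. The lexicographic order well-orders the types. We show by induction on the type that, for every $\ell$, one can choose $k$ depending only on the type and $\ell$. For type zero, $F$ is constant.

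Otherwise let $P_1$ have the least degree, say $j$, and set $G(t)=\prod_{i\ge1}T^{P_i(t)}f_i$. This is a continuous map into the unit ball of $L^2(X)$, and $F=\langle G,\overline{f_0}\rangle$. For each $h$, the function $\langle G(t+h),G(t)\rangle$ has the same form as $F$, with the $2\ell$ polynomials
\[
P_i(t+h)-P_1(t),\qquad P_i(t)-P_1(t)\qquad(1\le i\le\ell).
\]
One of these is zero. For the new family $w_D,\dots,w_{j+1}$ are unchanged and $w_j$ has dropped by one. Families of at most $2\ell$ polynomials have only finitely many types, so by induction a single class $\mathcal C_{k-1}$ contains all these functions. Hence $F\in\mathcal C_k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:smoothing}]
Lemma \ref{lem:pet} shows that $G(t)=\prod_iT^{P_i(t)}f_i$ lies in $\mathcal V_k$ for some $k=k(\ell,D)$. Since $G$ is bounded and continuous,
\[
\int G\,d(\mu-S_R\mu)=\sum_{j\ge0}\int G\,d\Delta_{2^jR}\mu .
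\]
Apply Lemma \ref{lem:main} to each term and sum.
\end{proof}

Suppose that $G$ is a bounded measurable function on $\R$, with values in a separable Hilbert space, and that $N^{-1}\int_0^NG\to g$ as $N\to\infty$. Then $\int_0^\infty G(\lambda t)w(t)\,dt\to g\int_0^\infty w$ for step functions $w$, and hence for all integrable $w$. Since $K$ is a compact subset of $(0,\infty)$, we have $\int_{-\infty}^0|S_R\mu|\lesssim R^{-1}$. Therefore
\begin{equation}\label{cesaro}
\limsup_{\lambda\to\infty}\Big\|\int G(\lambda t)\,dS_R\mu(t)-g\Big\|\lesssim R^{-1}\|G\|_\infty .
\end{equation}

\begin{proof}[Proof of Corollary \ref{cor:erg}]
Austin \cite{Aus} proved that $N^{-1}\int_0^N\prod_iT^{P_i(t)}f_i\,dt$ converges in $L^2(X)$. Combine \eqref{cesaro} with Theorem \ref{thm:smoothing} for the polynomials $P_i(\lambda\,\cdot)$, and let $R\to\infty$.
\end{proof}

For the main term in Theorem \ref{thm:main} we use two known results. Let $T_{il}$ be finitely many commuting invertible transformations that preserve a probability measure $m$, let $p_{il}\in\Z[n]$, and let $A$ be a measurable set. Then the sequence
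\begin{equation}\label{discrete}
m\Big(A\cap\bigcap_i\Big(\prod_lT_{il}^{p_{il}(n)}\Big)^{-1}A\Big),\qquad n\ge1,
\end{equation}
has a Ces\`aro limit, by Walsh \cite{Wal}. If $m(A)>0$ and all $p_{il}(0)=0$, then this limit is positive, by Bergelson and Leibman \cite{BL}.

\begin{prop}\label{prop:count}
Let $P_1,\dots,P_\ell$ vanish at $0$. Let $Q_j\subset\R^d$ be cubes whose side lengths tend to infinity, and let $E_j\subset Q_j$ satisfy $|E_j|\ge\varepsilon|Q_j|$. After passing to a subsequence, there is $\lambda_0\ge1$ with the following property. For every $\lambda_1\ge\lambda_0$, if $j$ is large enough, then for each $\lambda\in[\lambda_0,\lambda_1]$ the set $E_j$ contains a pattern \eqref{pattern} with $t\in\lambda K$.
\end{prop}

\begin{proof}
Identify opposite faces of $Q_j$ to obtain a torus $X_j$, with normalized measure. Put $P_0=0$ and
\[
F_j(t)=\int_{X_j}\prod_{i=0}^\ell\mathbf 1_{E_j}(x+P_i(t))\,dx .
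\]
We may assume that $F_j\to F$ in the weak-$*$ topology of $L^\infty(\R)$. We claim that $N^{-1}\int_0^NF$ converges to some $c>0$.

Write $P_i(n+s)=\sum_{l\ge0}n^lv_{il}(s)$. The maps $T_{il}(x,s)=(x+v_{il}(s),s)$ generate a measure preserving action of some $\Z^r$ on $X_j\times[0,1]$. Recording the visits to $E_j\times[0,1]$ gives a shift invariant probability measure on $\{0,1\}^{\Z^r}$. Let $m$ be a weak limit point of these measures, and let $A$ be the set of configurations equal to $1$ at the origin. Then $m(A)\ge\varepsilon$. For the shifts and the polynomials $p_{il}(n)=n^l$, the quantity \eqref{discrete} equals
\[
\lim_j\int_0^1F_j(n+s)\,ds=\int_n^{n+1}F .
\]
So the limit $c$ exists. Repeat the construction with the expansion $P_i(ns)=\sum_{l\ge1}n^l\tilde v_{il}(s)$. Now all the $p_{il}$ vanish at $0$, and \eqref{discrete} equals $n^{-1}\int_0^nF$. Hence $c>0$.

Fix $R$ so large that the bounds in Theorem \ref{thm:smoothing} and in \eqref{cesaro} are below $c/8$. Then there is $\lambda_0\ge1$ such that $\int F(\lambda t)\,dS_R\mu(t)\ge3c/4$ for all $\lambda\ge\lambda_0$. The dilates of $S_R\mu$ by the factors $\lambda\in[\lambda_0,\lambda_1]$ form a compact subset of $L^1(\R)$. So for large $j$ we have $\int F_j(\lambda t)\,dS_R\mu(t)\ge5c/8$ for all these $\lambda$. Theorem \ref{thm:smoothing}, applied to the translation flow on $X_j$, gives
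\[
\int F_j(\lambda t)\,d\mu(t)\ge c/2 .
\]
Thus $F_j(t)\ge c/2$ for some $t\in\lambda K$. The patterns that wrap around the torus contribute $o(1)$ to $F_j(t)$ as $j\to\infty$, uniformly for bounded $t$. This proves the proposition.
\end{proof}

Theorem \ref{thm:main} follows by taking $E_j=E\cap Q_j$ for suitable cubes. If Corollary \ref{cor:cube} were false, we could take a counterexample for $\delta=1/j$ and dilate it by the factor $j$. The resulting sets would contradict Proposition \ref{prop:count} with $\lambda_1=2\lambda_0$.

\section{Non-concentration estimates}\label{sec:nonconc}

Bold letters denote finite words in $\{1,\dots,q\}$, possibly empty. For $\ba=a_1\cdots a_n$ let
\[
\vp_\ba=\vp_{a_1}\circ\dots\circ\vp_{a_n},\qquad r_\ba=\max_I|\vp_\ba'|,\qquad N_\ba=\vp_\ba''/\vp_\ba' .
\]
Fix $0<r_-\le r_+<1$ with $r_-\le|\vp_i'|\le r_+$. The chain rule gives
\begin{equation}\label{cocycle}
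N_{\ba\bb}=N_\bb+\vp_\bb'\cdot N_\ba\circ\vp_\bb .
\end{equation}
Summing a geometric series, we obtain the distortion bounds
\begin{equation}\label{distortion}
|N_\ba|\lesssim1,\qquad|\vp_\ba'|\approx r_\ba,\qquad r_{\ba\bb}\approx r_\ba r_\bb .
\end{equation}

A \emph{random word} has independent letters with law $(p_1,\dots,p_q)$. Let $\ba$ be a random word of length $n$. By \eqref{distortion}, $\EE\log r_\ba$ is additive in $n$ up to a bounded error, so it equals $-n\log\theta+O(1)$ for some $\theta>1$. Changing one letter changes $\log r_\ba$ by $O(1)$. McDiarmid's bounded differences inequality therefore gives a constant $c>0$ with
\begin{equation}\label{ldp}
\PP(r_\ba\notin\theta^{-n\pm s})\lesssim e^{-cs^2/n}\qquad(s>0).
\end{equation}

We use nonlinearity through the following standard consequence; compare \cite[Section 2.1]{ARW}.

\begin{lem}\label{lem:uni}
There is $c>0$ such that the following holds for all large $j_0$. If $I'\subset I$ is an interval of length at most $r_+^{j_0}|I|$, then there are words $\bv,\bv'$ of length $j_0$ such that $N_{\bu\bv}-N_{\bu'\bv'}\ge c$ on $I'$ for all words $\bu,\bu'$.
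\end{lem}

\begin{proof}
If $\bv$ has length $j$, then $|N_{\bu\bv}-N_\bv|\lesssim r_+^j$. So every left-infinite word $\omega=\cdots\omega_2\omega_1$ defines a continuous function $N_\omega=\lim_nN_{\omega_n\cdots\omega_1}$, and \eqref{cocycle} holds with $\omega$ in place of $\ba$.

Suppose that $N_\omega(x)$ is independent of $\omega$ for some $x\in I$. By \eqref{cocycle} the same holds at every point $\vp_\bb(x)$, and by continuity it holds on $K$. Fix $\omega$ and choose a $C^2$ diffeomorphism $h$ with $h''/h'=N_\omega$. For $g_i=h\circ\vp_i\circ h^{-1}$, the chain rule gives
\[
h'\cdot(g_i''/g_i')\circ h=N_{\omega i}-N_\omega .
\]
The right side vanishes on $K$, contrary to nonlinearity.

So each point of $I$ has a neighbourhood on which some difference $N_\omega-N_{\omega'}$ has a positive lower bound. Pass to a finite cover. For large $j_0$, the interval $I'$ lies in one member of the cover, and we take for $\bv,\bv'$ the last $j_0$ letters of the corresponding $\omega,\omega'$.
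\end{proof}

Conversely, if $g_i''=0$ on $h(K)$ for some $h$ and all $i$, then the chain rule gives $N_\omega=h''/h'$ on $K$ for every $\omega$. For a M\"obius map $\vp_i$ with repelling fixed point $x_i\in\R$ we have $N_{\cdots iii}(x)=-2/(x-x_i)$. The maps $1/(a+x)$ and $1/(a+1+x)$ have different repelling fixed points, which justifies the example after Theorem \ref{thm:main}.

\begin{lem}\label{lem:derivative}
There is $\alpha\in(0,1)$ such that, for every word $\bu$, every $z\in I$ and every interval $J$, a random word $\ba$ of length $n$ satisfies
\[
\PP\big(\log|\vp_{\bu\ba}'(z)|\in J\big)\lesssim(|J|+\theta^{-n})^\alpha .
\]
\end{lem}

\begin{proof}
Fix $j_0$ so large that Lemma \ref{lem:uni} holds and that two words of length $j_0$ map $I$ to disjoint intervals.

Let $Y$ be a real function of $\ba$, and reveal the letters of $\ba$ in a fixed order. Suppose there is $A>0$ with the following property. Whenever $j$ letters have been revealed, where $j_0\le j\le n-j_0$, there are two choices of the next $j_0$ letters for which the sets of possible values of $Y$ are at distance $\gtrsim Ar_-^j$. If this distance exceeds $|J|$, then one of the two choices rules out $Y\in J$, and that choice has probability at least $(\min_ip_i)^{j_0}$. Applying this at successive multiples $j$ of $j_0$ gives
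\begin{equation}\label{tree}
\PP(Y\in J)\lesssim(|J|/A+\theta^{-n})^{\beta}
\end{equation}
for a constant $\beta\in(0,1)$.

We use \eqref{tree} for two functions. For $Y=\vp_\ba(z)$ it holds with $A=1$, by revealing letters from the left. For
\[
Y=\log\frac{\vp_{\bu\ba}'(x)}{\vp_{\bu\ba}'(x')}=\int_{x'}^xN_{\bu\ba},\qquad x\ne x',
\]
it holds with $A=|x-x'|$, by revealing letters from the right. Indeed, write $\bu\ba=\bu'\bv\bb$, where $\bb$ consists of the $j$ revealed letters and $\bv$ of the next $j_0$. Then
\[
Y=\int_{x'}^xN_\bb+\int_{\vp_\bb(x')}^{\vp_\bb(x)}N_{\bu'\bv},
\]
and Lemma \ref{lem:uni} with $I'=\vp_\bb(I)$ supplies the two choices of $\bv$.

To prove the lemma we may assume $\theta^{-n}\le|J|\le1$. Split $\ba=\bb\bc$ into two words of length $n/2+O(1)$, and let $\bc'$ be an independent copy of $\bc$. By the Cauchy--Schwarz inequality in $\bb$, the square of the probability in the lemma is at most
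\[
\PP\Big(\big|\log|\vp_{\bu\bb\bc}'(z)|-\log|\vp_{\bu\bb\bc'}'(z)|\big|\le|J|\Big).
\]
Put $x=\vp_\bc(z)$ and $x'=\vp_{\bc'}(z)$. The first case of \eqref{tree} shows that $|x-x'|\le|J|^{1/2}$ has probability $\lesssim|J|^{\beta/2}$. For any other fixed pair $\bc,\bc'$, the displayed event confines $\log(\vp_{\bu\bb}'(x)/\vp_{\bu\bb}'(x'))$ to an interval of length $2|J|$. By the second case of \eqref{tree}, this too has probability $\lesssim|J|^{\beta/2}$. Take $\alpha=\beta/4$.
\end{proof}

We also need that high convolution powers of $\mu$ have dimension close to one, uniformly over cylinders. Flattening results of this kind are due to Rossi and Shmerkin \cite{RS} and Khalil \cite{Kha}. In our setting there is a short direct proof.

\begin{lem}\label{lem:flat}
For every $\varepsilon\in(0,1)$ there is an integer $M$ with the following property. Let $\bc$ be a word, let $Z_1,\dots,Z_M$ be independent with law $\mu$, and put $W=r_\bc^{-1}\sum_i\vp_\bc(Z_i)$. Then $\PP(W\in J)\le|J|^{1-\varepsilon}$ for every interval $J$.
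\end{lem}

\begin{proof}
Let $M$ be even. The implicit constants in this proof do not depend on $M$. Let $Q(t)$ be the supremum of $\PP(W\in J)$ over intervals of length $t$. Fix $t\in(0,1)$ and put $t'=t\sqrt M$.

Generate $Z_i$ from an infinite random word, and stop at the first prefix $\ba_i$ with $r_{\ba_i}\le t$. Given these prefixes, the summands of $W$ are independent, and each is the image of a variable with law $\mu$ under a map whose derivative has size $\approx t$. As $\mu$ is not a point mass, each summand has variance $\approx t^2$, and it ranges over an interval of length $\lesssim t$.

Write $W=\overline W+W_1+W_2$, where $\overline W$ is the conditional mean and $W_1,W_2$ are the centred sums over the two halves of the indices. Conditionally on the prefixes, the Berry--Esseen theorem shows that each of $W_1,W_2$ lies in a given interval of length $t$ with probability $\lesssim M^{-1/2}$. Let $|J|=t$. If $W\in J$, then one of $|W_1|,|W_2|$ is at least $\frac12\operatorname{dist}(\overline W,J)$. Use Chebyshev's inequality for that half and the preceding bound for the other. This gives
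\[
\PP(W\in J\mid\ba_1,\dots,\ba_M)\lesssim M^{-1/2}\big(1+\operatorname{dist}(\overline W,J)/t'\big)^{-2}.
\]
Also $|W-\overline W|\lesssim t'$ with conditional probability at least $1/2$. So $\overline W$ lies in a given interval of length $t'$ with probability $\lesssim Q(t')$. Summing over a partition of $\R$ into such intervals, we get
\[
Q(t)\le C_0M^{-1/2}Q(t\sqrt M).
\]
Choose $M$ with $C_0\le M^{\varepsilon/2}$. If $j$ is the least integer with $tM^{j/2}\ge1$, then $j$ iterations give $Q(t)\le M^{-j(1-\varepsilon)/2}\le t^{1-\varepsilon}$.
\end{proof}

\section{The main argument}\label{sec:main}

A function $w:\R\setminus\{0\}\to\mathbb C$ is a \emph{$B$-weight} if $|w|\le1$ and
\[
|w(y)-w(y')|\le B\,|\log(y/y')|\qquad\text{whenever }yy'>0 .
\]
If $w$ is a $B$-weight, then so is $w(y_0\,\cdot)$ for every $y_0\ne0$. For a word $\bu$, a point $z\in I$ and a random word $\ba$ of length $n$, define
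\[
\mu_n^{\bu,z,w}=\EE\; w\big(\vp_{\bu\ba}'(z)\big)\,\delta_{\vp_{\bu\ba}(z)} .
\]
We omit $\bu$ when it is empty.

\begin{prop}\label{prop:induction}
For every $k\ge0$ there is $\kappa_k\in(0,1]$ such that
\[
[\Delta_R\mu_n^{z,w}]_k\lesssim\theta^{-\kappa_kn}
\]
for all $n\ge1$, all $z\in I$, all $\theta^{\kappa_kn}$-weights $w$ and all $R\in\theta^{n\pm\kappa_kn}$.
\end{prop}

This implies Lemma \ref{lem:main}. Indeed $\mu=\int\mu_n^{z,1}\,d\mu(z)$, and for large $R$ we may apply the proposition with $\theta^n\le R<\theta^{n+1}$.

We will twice use the following linearization. Write $\ba=\bb\bc\bd$, where the three words have lengths $n-3m$, $2m$ and $m$, and put
\[
z_\bc=\vp_\bc(z),\qquad y=\vp_{\bu\bb}'(z_\bc).
\]
Since $|\vp_{\bc\bd}(z)-z_\bc|\le r_\bc|I|$, Taylor's formula and \eqref{distortion} give
\begin{equation}\label{linear}
\begin{split}
\vp_{\bu\ba}(z)&=\vp_{\bu\bb}(z_\bc)+y\,(\vp_{\bc\bd}(z)-z_\bc)+O(r_\bu r_\bb r_\bc^2),\\
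\vp_{\bu\ba}'(z)&=y\,\vp_{\bc\bd}'(z)\,e^{O(r_\bc)}.
\end{split}
\end{equation}
In both applications we choose $m$ and a parameter $s\le m/100$, each comparable to $n$. A word of length $l\le n$ is \emph{typical} if its value of $r$ lies in $\theta^{-l\pm s}$. By \eqref{ldp}, a random word of such a length is typical outside an event whose probability is exponentially small in $n$. The estimates are trivial for bounded $n$, so we always assume that $n$ is large.

\subsection{Step I: Fourier decay with weights}
This step follows the strategy of Baker, Khalil and Sahlsten \cite{BKS}, which combines flattening with non-concentration of derivatives and has a precursor in \cite{Kau84}.

\begin{prop}\label{prop:fourier}
There is $\kappa\in(0,1]$ such that $|\widehat{\mu_n^{\bu,z,w}}(\xi)|\lesssim\theta^{-\kappa n}$ for all $n,\bu,z$, all $\theta^{\kappa n}$-weights $w$ and all $\xi$ with $r_\bu|\xi|\in\theta^{n\pm\kappa n}$.
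\end{prop}

\begin{proof}
Take $\alpha$ from Lemma \ref{lem:derivative}, and take $M$ from Lemma \ref{lem:flat} with $\varepsilon=\alpha/4$. Put
\[
m=\lfloor n/4\rfloor,\qquad s=\frac{\alpha m}{100(2M+8)} .
\]
It is enough to prove a bound that is exponentially small in $n$ when $w$ is a $\theta^s$-weight and $r_\bu|\xi|\in\theta^{n\pm s}$. We may discard the event that one of $\bb,\bc,\bd$ is not typical. Fix a typical $\bc$.

For typical $\bb$ we have $|y|/r_\bu\in\theta^{-n+3m\pm2s}$. So there is a set $\mathcal Y$ of $O(n\theta^{2s})$ nonzero numbers such that each of these $y$ has some $y_0\in\mathcal Y$ of the same sign with $|\log(y/y_0)|\le\theta^{-2s}$. For $y_0\in\mathcal Y$ let
\[
\pi_{y_0}=\EE_\bd\;\mathbf 1_{\{\bd\text{ typical}\}}\,w\big(y_0\vp_{\bc\bd}'(z)\big)\,\delta_{(\vp_{\bc\bd}(z)-z_\bc)/r_\bc}.
\]
The errors in \eqref{linear} change the phase by $O(\theta^{-m+4s})$ and the weight by $O(\theta^{-2m+2s})$. Replacing $y$ by $y_0$ inside the weight costs $O(\theta^{-s})$. Hence, for fixed typical $\bb$, the average over $\bd$ has modulus at most
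\begin{equation}\label{inner}
\max_{y_0\in\mathcal Y}|\widehat{\pi_{y_0}}(\zeta)|+O(\theta^{-s}),\qquad\text{where }\zeta=\xi yr_\bc,\quad|\zeta|\in\theta^{m\pm4s}.
\end{equation}

Fix $\pi=\pi_{y_0}$ and put $T=2\theta^{m+4s}$. If $Z$ has law $\mu$ and is independent of $\bd$, then $\vp_\bd(Z)$ has law $\mu$. When $\bd$ is typical, $|\vp_{\bc\bd}(z)-\vp_{\bc\bd}(Z)|/r_\bc\lesssim\theta^{-m+s}$. By Lemma \ref{lem:flat}, the convolution power $|\pi|^{*M}$ therefore gives mass $\lesssim\theta^{-(m-s)(1-\varepsilon)}$ to each interval of length $2/T$. Majorizing $\mathbf 1_{[-T,T]}$ by a multiple of a Fej\'er kernel, we obtain
\[
\int_{-T}^T|\widehat\pi|^{2M}\lesssim T\sup_{|J|=2/T}|\pi|^{*M}(J)\lesssim\theta^{\varepsilon m+5s}.
\]
The measure $\pi$ is supported in $[-|I|,|I|]$, so $\widehat\pi$ has Lipschitz constant $O(1)$. Thus the subset of $[-T/2,T/2]$ on which $|\widehat\pi|>\theta^{-s}$ is covered by $O(\theta^{\varepsilon m+(2M+6)s})$ unit intervals. Taking the union over $\mathcal Y$ gives $O(n\theta^{\varepsilon m+(2M+8)s})$ unit intervals, which do not depend on $\bb$.

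The event that $\bb$ is typical and $\zeta$ lies in a given unit interval confines $\log|y|$ to an interval of length at most $\theta^{-m/2}$. Since $\bb$ has length at least $m$, Lemma \ref{lem:derivative} bounds its probability by $O(\theta^{-\alpha m/2})$. So \eqref{inner} is $O(\theta^{-s})$, except for a set of $\bb$ of probability
\[
\lesssim n\,\theta^{\varepsilon m+(2M+8)s-\alpha m/2}\le n\,\theta^{-\alpha m/8}.
\]
Averaging over $\bb$ and $\bc$ finishes the proof.
\end{proof}

\subsection{Step II: a van der Corput inequality for convolutions}
The next lemma does not involve the iterated function system.

\begin{lem}\label{lem:vdc}
Let $k\ge1$. Let $\rho$ be a finite positive measure, and let $\nu$ be a complex measure supported in $[-L,L]$ with $\|\nu\|\le1$. Let $R\ge1/L$ and let $R_0=2^{-i}R$ for an integer $i\ge0$. Then
\[
[\Delta_R(\rho*\nu)]_k\lesssim\|\rho\|\Big(\sup_{R\le|\xi|\le4R}|\widehat\nu(\xi)|+LR_0\Big)+\|\rho\|^{1/2}\Big(\sum_{R'}[\Delta_{R'}\rho]_{k-1}\Big)^{1/2},
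\]
where $R'$ runs through $R_0,2R_0,4R_0,\dots,8R$.
\end{lem}

\begin{proof}
Put $\sigma=\Delta_R\nu$, and let $A$ be the supremum in the statement. Then
\[
\|\sigma\|\lesssim1,\qquad\|\widehat\sigma\|_\infty\le A,\qquad\int|u|\,d|\sigma|(u)\lesssim L .
\]
Given $G\in\mathcal V_k$, define $U(t)=\int G(t+u)\,d\sigma(u)$ and $H(t)=\|U(t)\|^2$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{cs}
\Big\|\int G\,d\Delta_R(\rho*\nu)\Big\|^2=\Big\|\int U\,d\rho\Big\|^2\le\|\rho\|\int H\,d\rho .
\end{equation}
We have
\[
H(t)=\iint\langle G(t+u),G(t+u')\rangle\,d\sigma(u)\,d\overline\sigma(u'),
\]
and for fixed $u,u'$ the integrand belongs to $\mathcal C_{k-1}$. So $|\int H\,d\tau|\lesssim[\tau]_{k-1}$ for every complex measure $\tau$.

In an orthonormal basis, each coordinate of $U$ is a bounded function with spectrum in $[-4R,4R]$. Hence $H$ has spectrum in $[-8R,8R]$, and
\begin{equation}\label{split}
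\int H\,d\rho=\int H\,dS_{16R}\rho=\int H\,dS_{R_0}\rho+O\Big(\sum_{R'}[\Delta_{R'}\rho]_{k-1}\Big).
\end{equation}

It remains to bound the smooth term. Fix $t_0\in\R$ and let
\[
\chi(t)=R_0^{1/2}\big(1+R_0^2(t-t_0)^2\big)^{-1/2}.
\]
Then $\|\chi\|_2\lesssim1$, $\|\chi'\|_2\lesssim R_0$ and $R_0|\psi(R_0(t-t_0))|\lesssim\chi(t)^2$. Write
\[
\chi(t)U(t)=\int(\chi G)(t+u)\,d\sigma(u)+\int\big(\chi(t)-\chi(t+u)\big)G(t+u)\,d\sigma(u).
\]
By Plancherel's theorem for Hilbert space valued functions, the first term has $L^2$ norm $\lesssim A$. By Minkowski's inequality, the second has $L^2$ norm at most $\|\chi'\|_2\int|u|\,d|\sigma|\lesssim LR_0$. Thus $\int H\chi^2\lesssim(A+LR_0)^2$. Integrating in $t_0$ against $\rho$ gives
\[
\Big|\int H\,dS_{R_0}\rho\Big|\lesssim\|\rho\|(A+LR_0)^2 .
\]
Together with \eqref{cs} and \eqref{split}, this proves the lemma.
\end{proof}

\subsection{Step III: the induction}

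\begin{proof}[Proof of Proposition \ref{prop:induction}]
Every measure $\Delta_R\nu$ has total mass zero, so the case $k=0$ holds with $\kappa_0=1$. Let $k\ge1$ and assume the case $k-1$. With $\kappa$ from Proposition \ref{prop:fourier}, put
\[
m=\lfloor\kappa_{k-1}n/100\rfloor,\qquad s=\kappa m/100,\qquad n'=n-3m .
\]
Note that $\kappa_{k-1}n'\ge50m$. It is enough to prove a bound that is exponentially small in $n$ when $w$ is a $\theta^s$-weight and $R\in\theta^{n\pm s}$. We use \eqref{linear} with $\bu$ empty. Since $[\,\cdot\,]_k$ is a seminorm, we may fix a typical $\bc$ and estimate $[\Delta_R\tau]_k$, where
\[
\tau=\EE_{\bb,\bd}\;w\big(\vp_{\bb\bc\bd}'(z)\big)\,\delta_{\vp_{\bb\bc\bd}(z)} .
\]

We first sort the words $\bb$ by the value of $y=\vp_\bb'(z_\bc)$. Let $(y_j)$ list the real numbers, of either sign, for which $|y_j|\in\theta^{-n'\pm2s}$ and $\log|y_j|$ is an integer multiple of $\theta^{-2m}$. There are $O(n\theta^{2m})$ of them. Set
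\[
w_j(y)=\max\big(0,\,1-\theta^{2m}|\log(y/y_j)|\big)\quad\text{if }yy_j>0,
\]
and $w_j(y)=0$ otherwise. Each $w_j$ is a $\theta^{2m}$-weight. We have $\sum_jw_j(y)\le1$, with equality when $\bb$ is typical. Define
\[
\rho_j=\mu_{n'}^{z_\bc,w_j},\qquad\nu_j=\EE_\bd\;w\big(y_j\vp_{\bc\bd}'(z)\big)\,\delta_{y_j(\vp_{\bc\bd}(z)-z_\bc)} .
\]
The measures $\rho_j$ are positive, $\sum_j\|\rho_j\|\le1$, and $\|\nu_j\|\le1$.

Suppose that $w_j(y)\ne0$. Then $r_\bb\approx|y_j|$ and $|y-y_j|\lesssim\theta^{-2m}|y_j|$. So \eqref{linear} gives
\begin{align*}
\vp_{\bb\bc\bd}(z)&=\vp_\bb(z_\bc)+y_j(\vp_{\bc\bd}(z)-z_\bc)+O(\theta^{-n-m+4s}),\\
w\big(\vp_{\bb\bc\bd}'(z)\big)&=w\big(y_j\vp_{\bc\bd}'(z)\big)+O(\theta^{-2m+2s}).
\end{align*}
Since $\|\Delta_R(\delta_x-\delta_{x'})\|\lesssim R|x-x'|$, it follows that
\begin{equation}\label{approx}
\Big\|\Delta_R\Big(\tau-\sum_j\rho_j*\nu_j\Big)\Big\|\lesssim\theta^{-m/2}+\PP(\bb\text{ is not typical}).
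\end{equation}

We apply Lemma \ref{lem:vdc} to each convolution. The measure $\nu_j$ is supported in $[-L,L]$ with $L=\theta^{-n+m+4s}$, and $RL\ge1$. Choose $R_0=2^{-i}R$ in $[\theta^{n-2m},2\theta^{n-2m})$. Then $LR_0\lesssim\theta^{-m/2}$.

Up to a translation, $\nu_j$ is the dilate by $y_j$ of the measure $\mu_m^{\bc,z,w(y_j\cdot)}$. If $R\le|\xi|\le4R$, then $r_\bc|y_j\xi|\in\theta^{m\pm5s}$. Since $5s\le\kappa m$, Proposition \ref{prop:fourier} gives
\[
\sup_{R\le|\xi|\le4R}|\widehat{\nu_j}(\xi)|\lesssim\theta^{-\kappa m}.
\]

There are $O(n)$ values of $R'$ in Lemma \ref{lem:vdc}, and all lie in $[\theta^{n'},\theta^{n'+4m}]$. Since $\kappa_{k-1}n'\ge50m$, both these frequencies and the weights $w_j$ are covered by the induction hypothesis at length $n'$. Hence
\[
[\Delta_{R'}\rho_j]_{k-1}\lesssim\theta^{-50m}.
\]
Summing the resulting bounds over $j$, we obtain
\[
\sum_j[\Delta_R(\rho_j*\nu_j)]_k\lesssim\big(\theta^{-\kappa m}+\theta^{-m/2}\big)\sum_j\|\rho_j\|+n\theta^{2m}\cdot n^{1/2}\theta^{-25m}.
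\]
This bound and \eqref{approx} are exponentially small in $n$, uniformly in $z$, $w$, $R$ and $\bc$. The proposition follows for a sufficiently small $\kappa_k$.
\end{proof}

\end{document}
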